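\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{teo}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lema}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Binding energy of attracting bosons in the plane]{The binding energy of many bosons in the plane with attractive contact interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81V70, 35J10 (primary), 60H15, 26D10 (secondary)}

\begin{abstract}
We study the Schr\"odinger operator of $N$ bosons in $\RR^2$ with attractive contact interactions. We prove that its binding energy equals $\exp(8\pi N/a_*+O(N^{2/3}))$, where $a_*$ is the mass of the Townes soliton. This confirms the growth rate $(8.567\ldots)^N$ predicted by Hammer and Son. The estimates are uniform in the range of the approximating potentials. As an application we find the double exponential rate of the moments of the critical two-dimensional stochastic heat flow, and the best constant in a bound for its upper tail.
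\end{abstract}

\maketitle

\begin{flushleft}
{\small {\it Keywords:} Schr\"odinger operator, contact interaction, harmonic weight, Hardy inequality, stochastic heat flow.}
\end{flushleft}

\section{Introduction and main results}

Our subject is the Schr\"odinger operator of $N$ attracting particles in the plane,
$$L_{N,\e}=-\Delta-\sum_{1\le i<j\le N}V_\e(x_i-x_j),\qquad x=(x_1,\dots,x_N)\in\RR^{2N}.$$
Here $V_\e=4\pi\lambda_\e R_\e$, and $R_\ell(y)=\ell^{-2}R(y/\ell)$ for $\ell>0$. The standing hypotheses are:
\begin{enumerate}
\item[$(A_1)$] $R\in C^\infty(\RR^2)$ is radial, nonnegative, supported in the unit disc, and $\int R=1$,
\item[$(A_2)$] the Fourier transform of $R$ is nonnegative, so that $0\le\widehat R\le1$,
\item[$(A_3)$] $\lambda_\e=|\log\e|^{-1}+\theta|\log\e|^{-2}$ for a fixed $\theta\in\RR$.
\end{enumerate}
We want to estimate the binding energy
$$E_{N,\e}=-\inf\operatorname{spec}L_{N,\e}.$$
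As is well known, this number does not change if the operator is restricted to symmetric functions.

Let $a_*$ be the largest constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\frac{a_*}{2}\|u\|_4^4\le\|\nabla u\|_2^2\,\|u\|_2^2,\qquad u\in H^1(\RR^2).
\end{equation}
By \cite{W}, equality holds for the Townes soliton $Q$, the positive radial solution of $\Delta Q-Q+Q^3=0$, and $a_*=\|Q\|_2^2=11.70\ldots$. The functions $Q$ and $\nabla Q$ decay exponentially. Testing \eqref{GN} with a Gaussian, which is not an optimizer, gives $a_*<4\pi$. Thus
$$\kappa=\frac{4\pi}{a_*}>1.$$
In the next two theorems $C$, $N_0$, and $\e_0$ depend only on $R$ and $\theta$.

\begin{teo}\label{tw1}
If $N\ge N_0$ and $0<\e<\e_0$, then
$$\log E_{N,\e}\le2\min\big(\kappa N,|\log\e|\big)+CN^{2/3}.$$
\end{teo}

\begin{teo}\label{tw2}
If $N\ge N_0$ and $0<\e<\e_0$, then
$$\log E_{N,\e}\ge2\min\big(\kappa N,|\log\e|\big)-2\log N-C.$$
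\end{teo}

For fixed $N$ and $\e\to0$ the operators $L_{N,\e}$ converge in the norm resolvent sense to a self-adjoint operator $L_N$ (see \cite{GQT}, \cite{GH}). This is the Hamiltonian with contact interactions constructed in \cite{DFT} and \cite{DR}. Its binding energy is therefore $E_N=\lim_{\e\to0}E_{N,\e}$, and we obtain the following statement.

\begin{coro}\label{cor}
For large $N$ we have $cN^{-2}e^{2\kappa N}\le E_N\le e^{2\kappa N+CN^{2/3}}$. In particular,
$$\lim_{N\to\infty}E_N^{1/N}=e^{8\pi/a_*}=8.567\ldots.$$
\end{coro}

The same operators govern the moments of the It\^o equation
$$\partial_tZ_\e=\tfrac12\Delta Z_\e+\sqrt{2\pi\lambda_\e}\;\xi_\e Z_\e\quad\text{on }\RR^2,\qquad Z_\e(0,\cdot)=\psi,$$
where $\xi_\e$ is a centered Gaussian noise, white in time, with spatial covariance $R_\e$. Fix $t>0$ and nonnegative continuous functions $\varphi,\psi$ such that $\varphi$ has compact support, $\psi$ is bounded, and $\varphi\psi\not\equiv0$. For $X_\e=\int\varphi(y)Z_\e(t,y)\,dy$ the Feynman--Kac formula gives (see \cite{GQT})
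\begin{equation}\label{mom}
\EE X_\e^N=\big(e^{-tL_{N,\e}/2}\psi^{\otimes N},\varphi^{\otimes N}\big).
\end{equation}
The limit of $Z_\e$ as $\e\to0$ is the critical stochastic heat flow of Caravenna, Sun, and Zygouras (see \cite{CSZ}, \cite{T}).

\begin{teo}\label{tw3}
Let $X$ be a limit in law of $X_\e$ along a sequence $\e\to0$. Then for large $N$
\begin{equation}\label{momX}
\exp\big(cN^{-2}e^{2\kappa N}\big)\le\EE X^N\le\exp\big(e^{2\kappa N+CN^{2/3}}\big).
\end{equation}
Moreover,
$$\limsup_{z\to\infty}\frac{\log\PP(X>z)}{\log z\,\log\log z}=-\frac{a_*}{8\pi}.$$
\end{teo}

Exponential growth of $E_N$ was predicted by Rajeev \cite{R}. The constant $8.567\ldots$ was derived heuristically by Hammer and Son \cite{HS}. The best rigorous bounds known to us are $E_N\le e^{CN^2}$ (see \cite{DFT}, \cite{DR}, \cite{GQT}) and the estimate $\EE X^N\ge\exp(e^{cN})$, with an unspecified $c>0$, of Ganguly and Nam \cite{GN}. Stability of attractive planar Bose gases up to the constant $a_*$ was studied in \cite{LNR} and \cite{JV}. The latter paper reaches potentials of range $\exp(-N^\gamma)$ with $\gamma<1$, whereas Theorem \ref{tw1} concerns ranges exponentially small in $N$ and the zero range limit. Hammer and Son also predict that the ratios $E_{N+1}/E_N$ converge. We do not prove this finer statement, and we do not expect the error $N^{2/3}$ to be optimal.

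Our starting point is the paper of Dziuba\'nski and Preisner \cite{DP} on sums of potentials, each of which depends on the variables of a subspace of dimension at least three. They pass from the Schr\"odinger operator to the Laplacian by multiplying by a harmonic function $\w$, and they estimate each summand in its own subspace. Our potentials live on subspaces of dimension two, where $\w$ is unbounded. We therefore multiply by a product of truncated harmonic functions, one for each pair (a Jastrow factor). This leaves a soft pair potential and a sum of potentials living on subspaces of dimension four, which can again be treated one at a time. The truncation radius has to depend on the configuration, and we arrange this by a partition of unity. The three-particle cancellation and Hardy inequality used below have unweighted prototypes in \cite{HHLT}. The device of freezing all particles but one goes back to L\'evy-Leblond \cite{LL}.

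\section{Auxiliary lemmas}

In Sections 2--4 the constants $C,c>0$ depend only on $R$ and $\theta$, the number $N$ is large, and $\e$ is small. We drop the subscripts of $L_{N,\e}$, $E_{N,\e}$, $V_\e$, $\lambda_\e$. We write $x_{ij}=x_i-x_j$, $r=|y|$, and $B(s)=\{y\in\RR^2:|y|\le s\}$. Since $R(0)>0$ by $(A_2)$, we can fix $b\in(0,1/4)$ with $R\ge c$ on $B(2b)$. Put
$$A=\max\Big(b^{-1},\ \exp\Big(-\int R(y)\log|y|\,dy\Big)\Big).$$

\begin{lema}\label{lem_w}
There are a smooth radial solution of $\Delta\w+\frac12V\w=0$ and a number $a$ with $|\log a|\le C$ such that
$$\w=\log(a/r)\ \text{ for }r\ge\e,\qquad0\le-r\w'\le1,\qquad0\le V\w\le C\e^{-2}.$$
\end{lema}
\begin{proof}
The radial solution with $\w_0(0)=1$ satisfies $-r\w_0'(r)=\lambda\int_{B(r)}R_\e\w_0$. As long as $0\le\w_0\le1$, the right side lies between $0$ and $C\lambda r^2/\e^2$. Hence $1-C\lambda\le\w_0\le1$ on $B(\e)$. Divide $\w_0$ by $\lambda\int R_\e\w_0=\lambda(1+O(\lambda))$ and call the result $\w$. Then $-r\w'$ increases from $0$ to $1$ on $[0,\e]$ and equals $1$ afterwards. On $B(\e)$ we have $\w=\lambda^{-1}+O(1)=|\log\e|+O(1)$. It remains to define $a$ by $\log(a/\e)=\w(\e)$.
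\end{proof}

For $A\e\le\ell\le c$ we truncate $\w$ at the radius $\ell$ by setting
$$h=R_\ell*\log(a/|\cdot|),\qquad\La=h|_{r=\e},\qquad f=1+\frac{\w-h}{\La},\qquad K=\nabla\log f.$$

\begin{lema}\label{lem_f}
We have $\La=|\log\ell|+O(1)$ and $f=1$ outside $B(\ell)$. Furthermore:
\begin{enumerate}[(a)]
\item $1\le f\le1+\La^{-1}\log(\ell/r)\le(\ell/r)^{1/\La}$ on $B(\ell)$,
\item $(1-C\lambda)\,2\pi\La^{-1}R_\ell\le\Delta f+\frac12Vf\le2\pi\La^{-1}R_\ell$,
\item $K$ is odd, $|K|\le\La^{-1}r^{-1}$, and $|\nabla K|\le C\La^{-1}r^{-2}$.
\end{enumerate}
\end{lema}
\begin{proof}
The function $h$ is radial, $\Delta h=-2\pi R_\ell$, and $-rh'=\int_{B(r)}R_\ell\in[0,1]$. Also $h\le\log(a/r)$, with equality for $r\ge\ell$. On $B(\ell)$,
$$\log(a/\ell)\le h\le h(0)\le\log(aA/\ell)\le\log(a/\e).$$
By Lemma \ref{lem_w}, $\log(a/\max(r,\e))\le\w\le\log(a/r)$. These facts give the first two assertions and (a). Next,
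$$\La\big(\Delta f+\tfrac12Vf\big)=2\pi R_\ell-\tfrac12V(h-\La).$$
On $B(\e)$ we have $0\le h-\La\le C\e^2/\ell^2$ and $R_\ell\ge c\ell^{-2}$. Hence $0\le V(h-\La)\le C\lambda R_\ell$, which is (b). Finally, $|f'|\le\La^{-1}r^{-1}$ and $|\Delta f|\le C\La^{-1}r^{-2}$. Since $f$ is radial and $f\ge1$, (c) follows.
\end{proof}

Our weight is $F(x)=\prod_{i<j}f(x_{ij})$. For a real function $\Phi\in C_c^\infty(\RR^{2N})$ we use the notation
$$T=\int F^2|\nabla\Phi|^2\,dx,\qquad\av{g}=\int gF^2\Phi^2\,dx.$$
Integration by parts gives
\begin{equation}\label{gsr}
\big(L(F\Phi),F\Phi\big)=T-\av{U}-\av{W},
\end{equation}
where
$$U=\sum_{i\ne j}\frac{\Delta f+\frac12Vf}{f}(x_{ij}),\qquad W=\sum_{i,j,k\ \mathrm{distinct}}K(x_{ij})\cdot K(x_{ik}).$$
To estimate $W$ define
$$\rho_{ijk}^2=|x_{ij}|^2+|x_{ik}|^2+|x_{jk}|^2,\qquad S_\ell=\sum_{i<j<k}\rho_{ijk}^{-2}\,\one_{\{\rho_{ijk}\le4\ell\}}.$$
Observe that $\rho_{ijk}^2=3|z|^2$, where $z$ is the orthogonal projection of $x$ on a four-dimensional subsp' determined by $i,j,k$. Applying the Hardy inequality in each of these subspaces and summing, we get
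\begin{equation}\label{hardy0}
\int S_\ell\Phi^2\le CN^2\int|\nabla\Phi|^2.
\end{equation}

\begin{lema}\label{lem_W}
We have $|W|\le C\La^{-2}S_\ell$.
\end{lema}
\begin{proof}
Consider the triple $\{1,2,3\}$. Let $|x_{12}|$ be the shortest side of the triangle and $d\sim\rho_{123}$ the longest one. The contribution of the triple to $W$ is
$$2K(x_{12})\cdot\big(K(x_{13})-K(x_{23})\big)+2K(x_{13})\cdot K(x_{23}).$$
It vanishes unless two sides are at most $\ell$, and in that case $\rho_{123}\le4\ell$. Both $|x_{13}|$ and $|x_{23}|$ are at least $d/2$. Moreover,
$$|K(x_{13})-K(x_{23})|\le C\La^{-1}|x_{12}|\,d^{-2}.$$
For $|x_{12}|\le d/4$ this follows from the bound on $\nabla K$, and otherwise from the bound on $K$. Thus the contribution is at most $C\La^{-2}d^{-2}$ in absolute value.
\end{proof}

Close pairs of particles will be counted by the smooth function
$$P_\ell(x)=\sum_{i,j=1}^NR(x_{ij}/\ell),$$
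in which the terms with $i=j$ are included. Divide the plane into squares $I$ of side $b\ell$, and let $n_I$ be the number of particles in $I$. By the choice of $b$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{count}
c\sum_In_I^2\le P_\ell\le C\sum_In_I^2,\qquad P_{A\ell}\le C_0P_\ell,
\end{equation}
with a constant $C_0\ge1$. From now on $m=N^{2/3}$. The next two lemmas use the hypothesis
\begin{equation}\label{dilute}
\La\ge N\qquad\text{and}\qquad P_\ell\le2C_0m^2\ \text{ on }\operatorname{supp}\Phi.
\end{equation}
If $P_\ell(x)\le2C_0m^2$, then by \eqref{count} each disc of radius $5\ell$ contains at most $Cm$ particles, and at most $Cm^3$ triples satisfy $\rho_{ijk}\le5\ell$.

\begin{lema}\label{lem_H}
If \eqref{dilute} holds, then $\av{S_\ell}\le Cm^2T+Cm^3\ell^{-2}\av1$.
\end{lema}
\begin{proof}
Let $S'$ be the sum of $\rho_{ijk}^{-2}$ over the triples with $\rho_{ijk}\le5\ell$. Let $S_i'$ be the part of this sum coming from the triples that contain $i$. Fix a smooth function $\zeta$ on $(0,\infty)$ which equals $\log\rho$ for $\rho\le4$ and is constant for $\rho\ge5$, and put
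$$G=\sum_{i<j<k}\zeta(\rho_{ijk}/\ell).$$
In $\RR^4$ one has $\Delta\log|z|=2|z|^{-2}$ in the sense of distributions. An index belongs to at most $Cm^2$ of the triples counted in $S'$. Hence, on the support of $\Phi$,
\begin{equation}\label{G1}
\Delta G\ge6S'-Cm^3\ell^{-2},\qquad|\nabla G|^2\le Cm^2S'.
\end{equation}

We claim that for $i\ne l$
\begin{equation}\label{G2}
|(\nabla_i-\nabla_l)G|\le C|x_{il}|\,(S_i'+S_l').
\end{equation}
For the triples containing both $i$ and $l$ this follows from $(\nabla_i-\nabla_l)\rho_{ilk}^2=6x_{il}$. The other relevant triples come in pairs $\{i,j,k\}$, $\{l,j,k\}$. Write $\rho(y)$ for $\rho_{ijk}$ with $x_i$ replaced by $y$, and let $Z(y)=\nabla_y\zeta(\rho(y)/\ell)$. The pair contributes $Z(x_i)-Z(x_l)$. The function $\rho$ is $\sqrt2$-Lipschitz, $|Z|\le C\rho^{-1}$, and $|\nabla Z|\le C\rho^{-2}$. Assume, as we may, that $\rho(x_i)\le\rho(x_l)$. The contribution is zero if $\rho(x_i)>5\ell$. Otherwise it is at most $C|x_{il}|\rho(x_i)^{-2}$, by the mean value theorem when $|x_{il}|\le\rho(x_i)/4$ and by the bound on $Z$ in the opposite case. This proves \eqref{G2}.

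Since $K$ is odd and supported in $B(\ell)$, we infer that on the support of $\Phi$
$$|\nabla\log F\cdot\nabla G|=\Big|\sum_{i<l}K(x_{il})\cdot(\nabla_i-\nabla_l)G\Big|\le Cm\La^{-1}S'\le CN^{-1/3}S'.$$
Integrating by parts and using \eqref{G1} we obtain
\begin{align*}
6\av{S'}-Cm^3\ell^{-2}\av1&\le-2\int F^2\Phi\nabla\Phi\cdot\nabla G-2\av{\nabla\log F\cdot\nabla G}\\
&\le CmT^{1/2}\av{S'}^{1/2}+CN^{-1/3}\av{S'}.
\end{align*}
The lemma follows, because $\av{S_\ell}\le\av{S'}<\infty$.
\end{proof}

The constant $a_*$ enters through the following estimate.

\begin{lema}\label{lem_T}
If \eqref{dilute} holds, then
\begin{equation}\label{kin}
T\ge\frac{a_*}{2N\ell^2}\av{(1-CN^{-1/3})P_\ell-CN}.
\end{equation}
If $F$ is replaced by $1$, then \eqref{kin} holds for every $\Phi$ and every $\ell>0$.
\end{lema}
\begin{proof}
The H\"older inequality and \eqref{GN} imply that for real $u$ and $v$ on $\RR^2$
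\begin{equation}\label{keller}
\int|\nabla u|^2\ge\int vu^2-\frac{\|v\|_2^2}{2a_*}\int u^2.
\end{equation}
Fix $i$, freeze the particles $x_j$ with $j\ne i$, and let $u$ be $\Phi$ regarded as a function of $y=x_i$. We may assume that $u\not\equiv0$. Set
$$w(y)=\prod_{j\ne i}f(y-x_j)^2,\qquad Y_i(y)=\frac{a_*}N\sum_{j\ne i}R_\ell(y-x_j).$$
Let $P'$ denote the sum $P_\ell$ formed with the frozen particles only. Then $P'\le P_\ell(x)$ for every $x_i$, and in particular $P'\le2C_0m^2$. Since $\widehat R^{\,2}\le\widehat R$, the Plancherel theorem gives
$$\|Y_i\|_2^2\le a_*^2N^{-2}\ell^{-2}P'.$$
On a square $I$ of our grid only $n\le Cm$ factors of $w$ differ from $1$, and $4n/\La\le1$. By Lemma \ref{lem_f}(a) and the H\"older inequality,
$$\frac1{|I|}\int_Iw^2\le\Big(\sup_{y'}\frac1{|I|}\int_I\max\Big(1,\frac{\ell}{|y-y'|}\Big)dy\Big)^{4n/\La}\le1+CN^{-1/3}.$$
We also have $w\ge1$ and, by \eqref{count}, $\sum_I|I|\sup_IY_i^2\le CN^{-2}\ell^{-2}P'$. Consequently
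$$\|wY_i\|_2^2\le(1+CN^{-1/3})\,a_*^2N^{-2}\ell^{-2}P'.$$
We now apply \eqref{keller} with $v=wY_i$ and use $w\ge1$ twice:
$$\int w|\nabla u|^2\,dx_i\ge\int wu^2\Big(Y_i(x_i)-(1+CN^{-1/3})\frac{a_*P_\ell(x)}{2N^2\ell^2}\Big)dx_i.$$
Multiply by the remaining factors of $F^2$, integrate over the frozen variables, and sum over $i$. Since $\sum_iY_i(x_i)=a_*N^{-1}\ell^{-2}(P_\ell-NR(0))$, we arrive at \eqref{kin}. Hypothesis \eqref{dilute} served only to estimate $w$, so it is not needed when $F=1$.
\end{proof}

\section{Proof of Theorem \ref{tw1}}

Put $\La_*=\kappa N+DN^{2/3}$, where the constant $D$ will be chosen at the end. The constants in Lemmas \ref{lem5} and \ref{lem6} do not depend on $D$. If $A\e>e^{-\La_*}$, the theorem follows from the trivial bound $E\le N^2\|V\|_\infty\le CN^2\e^{-2}$. So assume that $A\e\le e^{-\La_*}$. Let $\ell_k=A^k\e$, and let $p\ge1$ be the largest integer with $\ell_p\le e^{-\La_*}$. It is enough to show that
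\begin{equation}\label{goal}
(L\Psi,\Psi)\ge-C\ell_p^{-2}\|\Psi\|_2^2\qquad\text{for real }\Psi\in C_c^\infty(\RR^{2N}).
\end{equation}

We split the configurations according to the first scale at which there are about $m^2$ close pairs. Take a smooth function $\vartheta$ equal to $\pi/2$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define $\alpha_k=\vartheta(P_{\ell_k}/m^2)$ and
$$\chi_k=\cos\alpha_k\prod_{j<k}\sin\alpha_j\quad(0\le k<p),\qquad\chi_p=\prod_{j<p}\sin\alpha_j.$$
Then $\sum_k\chi_k^2=1$. On the support of $\chi_k$ we have
\begin{equation}\label{supp}
P_{\ell_k}\ge m^2\ \text{ if }k<p,\qquad P_{\ell_k}\le C_0P_{\ell_{k-1}}\le2C_0m^2\ \text{ if }k\ge1.
\end{equation}

\begin{lema}\label{lem5}
We have $\sum_k|\nabla\chi_k|^2\le CN^{-7/3}\sum_k\chi_k^2S_{\ell_k}$.
\end{lema}
\begin{proof}
Induction on $p$ shows that
$$\sum_k|\nabla\chi_k|^2=\sum_{j<p}|\nabla\alpha_j|^2\prod_{i<j}\sin^2\alpha_i=\sum_k\chi_k^2\sum_{j\le k,\ j<p}|\nabla\alpha_j|^2.$$
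Suppose that $\nabla\alpha_j(x)\ne0$. Then $m^2\le P_{\ell_j}(x)\le2m^2$. Using the grid of scale $\ell_j$ and \eqref{count}, we get
$$|\nabla\alpha_j|^2\le Cm^{-4}\ell_j^{-2}\sum_In_I^3\le Cm^{-1}\ell_j^{-2}.$$
On the other hand, $\sum n_I^3\ge N^{-1}(\sum n_I^2)^2\ge cN^{5/3}$. Hence for $k\ge j$
$$S_{\ell_k}\ge\ell_j^{-2}\sum_I\binom{n_I}3\ge\ell_j^{-2}\Big(\frac1{27}\sum_In_I^3-N\Big)\ge cN^{5/3}\ell_j^{-2}.$$
We use the last bound for the smallest such $j$ and sum the geometric series. This gives $\sum_{j\le k,\,j<p}|\nabla\alpha_j|^2\le CN^{-7/3}S_{\ell_k}$.
\end{proof}

Let $\Psi_k=\chi_k\Psi$. By Lemma \ref{lem5} and the identity $(L\Psi,\Psi)=\sum_k(L\Psi_k,\Psi_k)-\int\Psi^2\sum_k|\nabla\chi_k|^2$, we have
\begin{equation}\label{ims}
(L\Psi,\Psi)\ge\sum_{k=0}^pJ_k,\qquad J_k=(L\Psi_k,\Psi_k)-CN^{-7/3}\int S_{\ell_k}\Psi_k^2.
\end{equation}

\begin{lema}\label{lem6}
If $D$ is large and $N\ge N_0(D)$, then for $0\le k\le p$
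$$J_k\ge\frac1{N\ell_k^2}\int\Big((cD-C)N^{-1/3}P_{\ell_k}-CN\Big)\Psi_k^2.$$
\end{lema}
\begin{proof}
Write $\ell=\ell_k$. First let $k\ge1$. Take the weight $F$ with truncation radius $\ell$ and put $\Phi=\Psi_k/F$. Then $\La\ge\La_*-C$, and \eqref{dilute} holds by \eqref{supp}. Lemma \ref{lem_f} gives $U\le2\pi\La^{-1}\ell^{-2}P_\ell$. From \eqref{gsr} and Lemma \ref{lem_W},
$$J_k\ge T-\frac{2\pi}{\La\ell^2}\av{P_\ell}-CN^{-2}\av{S_\ell}.$$
Since $m^3=N^2$, Lemma \ref{lem_H} yields
\begin{equation}\label{Jk}
J_k\ge(1-CN^{-1/3})T-\frac{2\pi}{\La\ell^2}\av{P_\ell}-C\ell^{-2}\av1.
\end{equation}
For $k=0$ take $F=1$, $\Phi=\Psi_0$, and $\La=1/\lambda\ge\La_*-C$. In this case $\sum_{i<j}V(x_{ij})\le2\pi\La^{-1}\ell^{-2}P_\ell$, and \eqref{Jk} follows from \eqref{hardy0}.

In both cases Lemma \ref{lem_T} applies and turns \eqref{Jk} into
$$J_k\ge\frac1{N\ell^2}\av{\Big(\frac{a_*}2-\frac{2\pi N}\La-CN^{-1/3}\Big)P_\ell-CN}.$$
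Finally, $a_*/2=2\pi/\kappa$ and $1/\kappa-N/\La\ge cDN^{-1/3}$.
\end{proof}

Now fix $D$ large. For $k<p$ we have $N^{-1/3}P_{\ell_k}\ge N$ on the support of $\Psi_k$, by \eqref{supp}, and so $J_k\ge0$. For $k=p$ Lemma \ref{lem6} gives $J_p\ge-C\ell_p^{-2}\|\Psi_p\|_2^2$. Thus \eqref{goal} follows from \eqref{ims}, and Theorem \ref{tw1} is proved. \qed

\section{Proof of Theorem \ref{tw2}}

Since $V\ge0$, the number $E_{N,\e}$ is nondecreasing in $N$. If $\kappa N>|\log\e|$, we replace $N$ by the integer part of $|\log\e|/\kappa$. Therefore it suffices to consider the case $\kappa N\le|\log\e|$, in which $\lambda\le C/N$. Set
$$\ell=e^{D-\kappa N},\qquad s=N\ell,$$
where $D\ge\log A$ is a large constant and $N\ge N_0(D)$. Then $\ell\ge A\e$ and $\La=\kappa N-D+O(1)$.

Let $u_0\ge0$ be the soliton $Q$, smoothly cut off to the disc $B(N)$ and normalized in $L^2$. By the exponential decay of $Q$ and $\nabla Q$,
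$$\|\nabla u_0\|_2^2\le\frac{a_*}2\|u_0\|_4^4+\frac CN,\qquad c\le\|u_0\|_4\le C,\qquad\|u_0\|_\infty+\|\nabla(u_0^2)\|_2\le C.$$
Our test function is
\begin{equation}\label{trial}
\Psi=F\Phi,\qquad\Phi(x)=\prod_{i=1}^Nu(x_i),\qquad u(y)=s^{-1}u_0(y/s).
\end{equation}

Because $\kappa>1$, the quotient $N/\La$ stays below a fixed number smaller than $1$. For any $n\le N$ points $y_j$, the H\"older inequality and Lemma \ref{lem_f}(a) give
\begin{equation}\label{out}
\int u(y)^2\prod_{j=1}^nf(y-y_j)^2\,dy\le1+Cs^{-2}\int_{B(\ell)}(\ell/r)^{2N/\La}\,dy\le1+CN^{-2}.
\end{equation}
Using \eqref{out} we can integrate out any set of particles, one after another, at the total cost of a factor $1+C/N$. Integrating out all particles gives $1\le\|\Psi\|_2^2\le2$. Integrating out all but one gives
$$T\le(1+C/N)N\|\nabla u\|_2^2\le s^{-2}\Big(\frac{2\pi}\kappa N\|u_0\|_4^4+C\Big).$$
Integrating out all but three, and using Lemma \ref{lem_W}, we get
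$$\av{|W|}\le CNs^{-4}\int_{\{\rho_{123}\le4\ell\}}\frac{f(x_{12})^2f(x_{13})^2f(x_{23})^2}{\rho_{123}^2}\,dx_{12}\,dx_{13}\le CNs^{-4}\ell^2\le Cs^{-2}.$$
Next, $F^2/f(x_{ij})\ge1$ and $\widehat R(\xi)\ge1-C|\xi|^2$. Hence Lemma \ref{lem_f}(b) implies
$$\av U\ge\Big(1-\frac CN\Big)\frac{2\pi N^2}\La\int u^2\,(R_\ell*u^2)\ge s^{-2}\Big(\frac{2\pi N^2}\La\|u_0\|_4^4-C\Big).$$
The constants here do not depend on $D$. Inserting the three estimates into \eqref{gsr} we obtain
$$(L\Psi,\Psi)\le s^{-2}\Big(2\pi N\Big(\frac1\kappa-\frac N\La\Big)\|u_0\|_4^4+C\Big)\le s^{-2}(C-cD).$$
For a fixed large $D$ this gives
\begin{equation}\label{var}
(L\Psi,\Psi)\le-s^{-2}\|\Psi\|_2^2,\qquad s^{-2}=e^{-2D}N^{-2}e^{2\kappa N},
\end{equation}
and Theorem \ref{tw2} follows. \qed

\section{Proof of Theorem \ref{tw3}}

In this section the constants may also depend on $t$, $\varphi$, and $\psi$. We first prove \eqref{momX} for $X_\e$, uniformly in $\e\le e^{-\kappa N}$.

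For the upper bound we use the exponential conjugation of Davies. Let $\eta(x)=\sum_i|x_i|$, so that $|\nabla\eta|^2=N$. For $g\in H^1(\RR^{2N})$ with compact support,
$$\operatorname{Re}\big(L(e^{\eta}g),e^{-\eta}g\big)=(Lg,g)-N\|g\|_2^2\ge-(E+N)\|g\|_2^2.$$
The same lower bound holds for bounded truncations of $\eta$ and all $g\in H^1$. Hence $\|e^{-\eta}e^{-tL/2}e^\eta\|_{2\to2}\le e^{t(E+N)/2}$, and \eqref{mom} gives
$$\EE X_\e^N\le\|e^{|\cdot|}\varphi\|_2^N\,\|e^{-|\cdot|}\psi\|_2^N\,e^{t(E+N)/2}.$$
It remains to apply Theorem \ref{tw1}.

For the lower bound choose a disc $B_0$ of area at most $1$ on which $\varphi,\psi\ge c$. The function $u$ from \eqref{trial} is supported in $B(N^2\ell)$. After a translation, $\Psi$ is therefore supported in $B_0^N$ for large $N$. By \eqref{var} and the Jensen inequality,
\begin{equation}\label{jen}
\|e^{-tL/4}\Psi\|_2\ge\exp(ts^{-2}/4).
\end{equation}
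Since $\Psi$ is not bounded uniformly in $\e$, we have to truncate it. We have $f\le1+\log^+(1/r)$, and the norm of $1+\log^+(1/|x_{12}|)$ in $L^q(B_0^N)$ is at most $Cq$. Also $\|u\|_\infty\le e^{CN}$. By the H\"older inequality,
$$\|\Psi\|_q\le e^{CN^2}(CqN^2)^{N^2},\qquad q\ge2.$$
Take $q=e^{(2\kappa+1)N}$ and $M=e^2\|\Psi\|_q$. Then $\log M\le CN^3$, and the function $\Psi'=\Psi\one_{\{\Psi>M\}}$ satisfies $\|\Psi'\|_2^2\le M^{2-q}\|\Psi\|_q^q=M^2e^{-2q}$. By Theorem \ref{tw1},
$$\|e^{-tL/4}\Psi'\|_2\le Me^{tE/4-q}\le1.$$
The semigroup preserves positivity and $0\le\Psi\le M\one_{B_0^N}+\Psi'$. Thus \eqref{mom} and \eqref{jen} lead to
$$\EE X_\e^N\ge c^{2N}\big\|e^{-tL/4}\one_{B_0^N}\big\|_2^2\ge c^{2N}M^{-2}\big(e^{ts^{-2}/4}-1\big)^2\ge\exp\big(cN^{-2}e^{2\kappa N}\big).$$
Every moment of $X_\e\ge0$ stays bounded as $\e\to0$. Hence the moments converge along our sequence, and \eqref{momX} is proved.

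We turn to the tail. For large $z$ let $N$ be the largest integer with $2\kappa N+CN^{2/3}\le\log\log z$. Then $\EE X^N\le z$, and so $\PP(X>z)\le z^{1-N}$. Since $N/\log\log z\to1/(2\kappa)$, the upper limit in the theorem is at most $-1/(2\kappa)=-a_*/(8\pi)$.

Conversely, suppose that $\beta>0$ and $\PP(X>z)\le z^{-\beta\log\log z}$ for all large $z$. In the formula
$$\EE X^N=N\int_{\RR}e^{N\sigma}\,\PP(X>e^\sigma)\,d\sigma$$
the integrand is at most $e^{-\sigma}$ for $\sigma\ge e^{(N+1)/\beta}$, provided $N$ is large. Therefore
$$\EE X^N\le\exp\big(Ne^{(N+1)/\beta}\big)+N.$$
Comparison with the lower bound in \eqref{momX} forces $\beta\le1/(2\kappa)$. This completes the proof of Theorem \ref{tw3}. \qed

\end{document}
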